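\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\crit}{\Sigma_{\mathrm{crit}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Critical energies for trigonometric potentials]{Critical energies for quasi-periodic Schr\"odinger cocycles with trigonometric potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

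\begin{abstract}
We prove that a one-frequency Schr\"odinger operator whose potential is a trigonometric polynomial has at most countably many critical energies, in the sense of Avila's global theory, unless the leading Fourier coefficient has modulus one. This holds for all irrational frequencies, and the exception is necessary. For every non-exceptional potential, singular continuous spectrum is therefore absent for almost all frequencies and phases.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

An irrational frequency $\alpha$ and a real analytic function $v$ on $\T=\R/\Z$ define the quasi-periodic Schr\"odinger operators
\begin{equation}\label{eq_op}
(H_x\psi)_n=\psi_{n-1}+\psi_{n+1}+v(x+n\alpha)\psi_n
\end{equation}
on $\ell^2(\Z)$. Their spectrum $\Sigma$ does not depend on the phase $x\in\T$.

When (\ref{eq_op}) is used to model lattice electrons in a magnetic field, $v$ typically has finitely many harmonics. Writing $e(x)=\mathrm{e}^{2\pi ix}$ and absorbing the constant term into the energy, we assume throughout that
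\begin{equation}\label{eq_v}
v(x)=\sum_{1\le|m|\le M}\lambda_m e(mx),\qquad \lambda_{-m}=\overline{\lambda_m},\quad \lambda_M\neq0 .
\end{equation}
The case $M=1$ is the almost Mathieu operator (AMO). For almost all $\alpha$ and $x$, its spectrum is absolutely continuous (ac) if $|\lambda_1|<1$, singular continuous (sc) if $|\lambda_1|=1$, and pure point if $|\lambda_1|>1$, see \cite{J}. With more harmonics the metal-insulator transition is expected to depend on the energy, giving rise to \emph{mobility edges} \cite{SE}.

The transition is detected by the Schr\"odinger cocycle $(\alpha,B^E)$ and its complexified Lyapunov exponent (LE),
\[
B^E(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\quad
L(\epsilon;E)=\lim_{n\to\infty}\frac1n\int_\T\log\Big\|\prod_{k=n-1}^0B^E(x+i\epsilon+k\alpha)\Big\|\ud x .
\]
Avila \cite{AvG} showed that $L$ is convex and piecewise linear in $\epsilon$, and that the \emph{acceleration} $\omega(E)=\frac1{2\pi}\partial_\epsilon^+L(0;E)$ is an integer. An energy $E\in\Sigma$ is \emph{supercritical} if $L(0;E)>0$, \emph{subcritical} if $L(0;E)=\omega(E)=0$, and \emph{critical} if $L(0;E)=0<\omega(E)$. We denote the set of critical energies by $\crit$.

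Subcritical energies carry ac spectrum \cite{AvK}, and supercritical energies carry localized states for almost every frequency \cite{BG}. The spectral picture is thus complete once $\crit$ is known to be negligible. Avila proved that $\crit$ is empty for a prevalent analytic $v$, and obtained in this way his \emph{spectral dichotomy} \cite{AvG,AvK}. However, prevalence in an infinite-dimensional space says nothing about a given potential, nor about the finite-dimensional family (\ref{eq_v}). For a given $v$ one knows that $\crit$ has zero Lebesgue measure \cite{AFK}. This leaves room for a Cantor set supporting sc spectrum, as happens for the critical AMO.

For the family (\ref{eq_v}), Marx, Shou and Wellens \cite{MSW} derived a sufficient condition for subcriticality from the \emph{complex Herman formula}
\begin{equation}\label{eq_herman}
L(\epsilon;E)=\log|\lambda_M|+2\pi M|\epsilon|,
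\end{equation}
which holds for $|\epsilon|$ beyond an explicit \emph{Herman radius}. On the other side, Herman's bound $L(0;E)\ge\log|\lambda_M|$ \cite{H} makes all of $\Sigma$ supercritical if $|\lambda_M|>1$. The mobility edges lie between these two regimes. In this paper we show that critical energies are negligible there for \emph{every} potential:

\begin{theorem}\label{thm_main}
Let $\alpha$ be irrational and let $v$ be as in (\ref{eq_v}), with $|\lambda_M|\ne1$. Then $\crit$ is compact and at most countable. More precisely, its $(M-1)$-st derived set is empty. In particular, $\crit$ is finite if $M=2$.
\end{theorem}

\begin{coro}\label{coro_dich}
Let $v$ be as in (\ref{eq_v}), with $|\lambda_M|\ne1$. For almost every $(\alpha,x)$, the operator $H_x$ has no sc spectrum. It is purely ac on $\{E:L(0;E)=0\}$, and pure point with exponentially decaying eigenfunctions on $\{E:L(0;E)>0\}$.
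\end{coro}

\begin{remark}
\begin{itemize}
\item[(i)] No smallness, largeness or genericity of $v$ is assumed. In a family $tv$, $t>0$, the only coupling excluded is $t=1/|\lambda_M|$.
\item[(ii)] The exception is necessary in every degree, and ``countable'' cannot be replaced by ``empty'' (see Sec.~\ref{sec_threshold}).
\end{itemize}
\end{remark}

Theorem \ref{thm_main} follows from a statement about the graph of $L(\cdot\,;E)$ \emph{inside} the Herman radius. For $1\le j\le M-1$, let $\cO_j$ be the set of real $E$ for which this graph contains a segment of slope $2\pi j$, and write
\begin{equation}\label{eq_lj}
L(\epsilon;E)=\ell_j(E)+2\pi j\epsilon
\end{equation}
on that segment. In the analogous formula for $j=M$ the intercept does not depend on $E$, by (\ref{eq_herman}). We prove that no other positive slope has this property.

\begin{theorem}\label{thm_lj}
Let $\alpha$ be irrational, $v$ as in (\ref{eq_v}), and $1\le j\le M-1$. Then $\cO_j$ is open, and $\ell_j$ is real analytic and not constant on any interval.
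\end{theorem}

Openness, analyticity, and the fact that critical energies are zeros of such functions are due to Avila \cite{AvG}. The new assertion is that $\ell_j$ is not constant. It is easy to see that a constant intercept is incompatible with the behavior of $L$ as $E\to\infty$. The difficulty is that the segment (\ref{eq_lj}) may shrink to a point on the way to infinity, so that analytic continuation is not available. We replace it by a unique continuation principle for Floquet multipliers of cocycles, which remains valid when LEs collide (Proposition \ref{prop_key}).

We mention some related work. The critical set has been computed for exactly solvable models, among them extended Harper's model \cite{AJM} and the models of \cite{WXYZZ}. Recent progress on general potentials, such as localization at large coupling and fixed Diophantine frequency \cite{CSZ,LWYZ} and the supercritical Ten Martini problem \cite{GJY}, concerns non-critical energies. Our passage to the Aubry dual uses the multiplicative Jensen formula of Ge, Jitomirskaya, You and Zhou \cite{GJYZ}, which extends a formula of Haro and Puig \cite{HP}. The unique continuation principle is inspired by Gonchar's theorem that functions with geometrically fast rational approximations are quasi-analytic \cite{Go}. Its proof adapts two ideas from localization theory: counting zeros of determinants by means of the rotation \cite{J,GS}, and estimating long-range Green's functions by Cramer's rule \cite{BJ}.

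The paper is organized as follows. Sec.~\ref{sec_inside} deduces Theorems \ref{thm_main} and \ref{thm_lj} from two propositions. The first, a two-variable Jensen formula, is proven in Sec.~\ref{sec_det}. The second, the unique continuation principle, is proven in Sec.~\ref{sec_uc}. Sec.~\ref{sec_appl} contains Corollary \ref{coro_dich} and further applications, and Sec.~\ref{sec_threshold} comments on the threshold $|\lambda_M|=1$.

\subsection{Some notation}
All cocycles are over the rotation by the fixed irrational $\alpha$, so we identify $(\alpha,A)$ with $A$. LEs are listed in decreasing order and with multiplicity. We write $t_+=\max\{t,0\}$, and $\wedge^kA$ for the $k$-th exterior power. The letter $\Lambda$ denotes a finite interval in $\Z$.

\section{Inside the Herman radius}\label{sec_inside}

We use the following known results.

\begin{theorem}[\cite{AvG,Jo}]\label{thm_avila}
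For $E\in\C$, the function $\epsilon\mapsto L(\epsilon;E)$ is non-negative, convex and piecewise linear with slopes in $2\pi\Z$. It is even if $E$ is real. Moreover, $L$ is continuous and $\omega$ is upper semicontinuous. The cocycle $B^E(\cdot+i\epsilon_0)$ is uniformly hyperbolic if and only if $L(\cdot\,;E)$ is positive and affine near $\epsilon_0$. For $\epsilon_0=0$ this happens if and only if $E\notin\Sigma$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.2 and 6.1]{AJS}}]\label{thm_ajs}
Let $A:\T\to GL(N,\C)$ be analytic. Suppose that its $k$-th LE is larger than the next one, and that the sum of the $k$ largest LEs of $A(\cdot+iy)$ is affine in $y$ near $0$. Then $A$ has a continuous dominated splitting whose dominating subspace has dimension $k$. Such a splitting persists under perturbation, and it depends holomorphically on the phase and on the cocycle.
\end{theorem}

The Aubry dual of the eigenvalue equation for (\ref{eq_op}) is
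\begin{equation}\label{eq_dual}
\sum_{1\le|m|\le M}\lambda_m\psi_{n-m}+2\cos(2\pi(\xi+n\alpha))\psi_n=E\psi_n .
\end{equation}
Let $\widehat B^E(\xi)$ be its $2M\times2M$ transfer matrix, which maps $(\psi_{M-1},\dots,\psi_{-M})$ to $(\psi_{M},\dots,\psi_{1-M})$. It is a polynomial in $E$ and a trigonometric polynomial in $\xi$, with constant non-zero determinant. We denote the LEs of $\widehat B^E(\cdot+iy)$ by $\gamma_i(y;E)$, and set
\[
\gamma_i(E)=\gamma_i(0;E),\qquad \Gamma_k(E)=\gamma_1(E)+\dots+\gamma_k(E).
\]

\begin{prop}\label{prop_jensen}
For all $E\in\C$ and $\epsilon,y\in\R$,
\begin{equation}\label{eq_jensen}
\max\{L(\epsilon;E),2\pi|y|\}=\log|\lambda_M|+2\pi M\epsilon+\sum_{i=1}^{2M}\big(\gamma_i(y;E)-2\pi\epsilon\big)_+ .
\end{equation}
\end{prop}

For $y=0$ this is the formula of \cite{GJYZ}. It says that the corners of $L(\cdot\,;E)$ are at the points $\gamma_i(E)/2\pi$. We need it for $y\ne0$ as well, and include a proof in Sec.~\ref{sec_det}.

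\begin{lemma}\label{lem_dual}
\begin{itemize}
\item[(i)] Let $E\in\R$, $1\le j\le M-1$ and $k=M-j$. Then $E\in\cO_j$ if and only if $\gamma_k(E)>\gamma_{k+1}(E)$. In this case $\ell_j(E)=\log|\lambda_M|+\Gamma_k(E)$ and $\Gamma_k(E)>0$.
\item[(ii)] If $E\in\C\setminus\Sigma$, then $\gamma_i(y;E)=\gamma_i(E)$ for all $i$ and all $2\pi|y|\le L(0;E)$.
\item[(iii)] As $E\to+\infty$, one has $|\gamma_i(E)|=\frac1M\log(E/|\lambda_M|)+o(1)$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Read off slope and intercept from (\ref{eq_jensen}) with $y=0$. Evenness of $L$ gives $\gamma_{2M+1-i}=-\gamma_i$. Hence $\gamma_k>\gamma_{k+1}\ge\gamma_M\ge0$, and $\Gamma_k>0$.

(ii) On the connected set $\C\setminus\Sigma$ the slope of $L$ at $\epsilon=0$ is locally constant, because uniform hyperbolicity is an open condition and the slope is quantized. It vanishes for real $E\notin\Sigma$, hence on all of $\C\setminus\Sigma$. By convexity, $L(\epsilon;E)\ge L(0;E)>0$ for all $\epsilon$. For $2\pi|y|\le L(0;E)$ the left side of (\ref{eq_jensen}) is thus independent of $y$, and its corners determine the $\gamma_i(y;E)$.

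(iii) By \cite[Proposition 2.1]{MSW}, the cocycle $B^E(\cdot+i\epsilon)$ is uniformly hyperbolic whenever $\min_x|E-v(x+i\epsilon)|>2$. With $t=|\lambda_M|\mathrm{e}^{2\pi M|\epsilon|}$, this minimum is at least $|E-t|-Ct^{1-1/M}$. Given $\kappa>0$, it follows that for large $E$ there is no corner with $|\log(t/E)|\ge\kappa$.
\end{proof}

We call $c\in\C\setminus\{0\}$ a \emph{Floquet multiplier} of an analytic cocycle $A$ if there are analytic maps $s:\T\to\C^N\setminus\{0\}$ and $\varphi:\T\to\C$ such that
\begin{equation}\label{eq_floquet}
A(\xi)s(\xi)=c\,\mathrm{e}^{\varphi(\xi)}s(\xi+\alpha),\qquad\int_\T\varphi\ud\xi=0 .
\end{equation}
The key result is that a constant multiplier cannot disappear, as long as the LEs are insensitive to complexifying the phase.

\begin{prop}[Unique continuation]\label{prop_key}
Let $\cU\subset\C$ be open and connected, and let
\[
A_E(\xi)=\sum_{|m|\le r}A_m(E)e(m\xi)\in GL(N,\C),\qquad E\in\cU,\ \xi\in\C,
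\]
with holomorphic $A_m$. Suppose that there is a continuous $h:\cU\to(0,\infty)$ such that the LEs of $A_E(\cdot+iy)$ do not depend on $y$ for $2\pi|y|\le h(E)$. If a fixed number $c$ is a Floquet multiplier of $A_E$ for all $E$ in a non-empty open subset of $\cU$, then $\log|c|$ is a LE of $A_E$ for every $E\in\cU$.
\end{prop}

The proof is given in Sec.~\ref{sec_uc}. We first show how the main results follow.

\begin{proof}[Proof of Theorem \ref{thm_lj}]
Let $k=M-j$ and $E_0\in\cO_j$. Choose a non-degenerate compact interval $J$ in the interior of the segment (\ref{eq_lj}). Then $L(\cdot\,;E_0)>0$ on $J$. So for small $|y|$ and $\epsilon\in J$, the left side of (\ref{eq_jensen}) equals $\ell_j(E_0)+2\pi j\epsilon$. Comparing slopes and intercepts, we find that the sum of the $k$ largest $\gamma_i(y;E_0)$ equals $\Gamma_k(E_0)$ for all small $|y|$.

By Theorem \ref{thm_ajs}, the cocycle $C_E:=\wedge^k\widehat B^E$ has a dominating invariant line for all $E$ in a disk $D\subset\C$ centered at $E_0$. In particular $\cO_j$ is open. The line is holomorphic in $(E,\xi)\in D\times\{|\im\xi|<\rho\}$ for some $\rho>0$. Holomorphic line bundles over the product of a disk and an annulus are trivial. Hence there are nowhere vanishing holomorphic $s_E(\xi)$ and $\mu_E(\xi)$, $1$-periodic in $\xi$, with
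\[
C_E(\xi)s_E(\xi)=\mu_E(\xi)s_E(\xi+\alpha),\qquad \int_\T\log|\mu_E(\xi)|\ud\xi=\Gamma_k(E).
\]

For a function $F$ of $(E,\xi)$ write $F^\sharp_E(\xi)=\overline{F_{\bar E}(\bar\xi)}$, entry by entry. The product $\mu\mu^\sharp$ is positive for real arguments. It therefore has a holomorphic, $1$-periodic logarithm which is real for real arguments. The function
\[
\Psi(E)=\int_\T\log\big(\mu_E\mu^\sharp_E\big)(\xi)\ud\xi
\]
is holomorphic on $D$ and equals $2\Gamma_k(E)$ for real $E$. By Lemma \ref{lem_dual} (i), $\ell_j$ is real analytic.

Suppose that $\ell_j$ is constant near $E_0$. Then $\Psi\equiv2\Gamma$ on $D$, where $\Gamma=\Gamma_k(E_0)>0$. Using the section $s_E\otimes s_E^\sharp$, we see that $\mathrm{e}^{2\Gamma}$ is a Floquet multiplier of
\[
A_E:=C_E\otimes C_E^\sharp
\]
for all $E\in D$. The LEs of $A_E(\cdot+iy)$ are the sums
\begin{equation}\label{eq_sums}
\sum_{i\in S}\gamma_i(y;E)+\sum_{i\in S'}\gamma_i(-y;\bar E),\qquad|S|=|S'|=k .
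\end{equation}
By Lemma \ref{lem_dual} (ii), Proposition \ref{prop_key} applies on $\cU=\C\setminus\Sigma$ with $h(E)=L(0;E)=L(0;\bar E)$. Thus $2\Gamma$ is one of the sums (\ref{eq_sums}), with $y=0$, for every $E\notin\Sigma$.

Now let $E\to+\infty$. By Lemma \ref{lem_dual} (iii), each of these sums is within $o(1)$ of an integer multiple of $\frac1M\log(E/|\lambda_M|)$. For large $E$ none of them can equal the fixed positive number $2\Gamma$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The sets
\[
K_j=\{E\in\Sigma:\ L(0;E)=0,\ \omega(E)\ge j\}
\]
are compact by Theorem \ref{thm_avila}, and $K_1=\crit$. By (\ref{eq_jensen}) we have $\omega(E)\le M$, and $\omega(E)=M$ forces $L(0;E)=\log|\lambda_M|$. Since $|\lambda_M|\ne1$, it follows that $K_M=\emptyset$.

Let $1\le j\le M-1$ and $E_0\in K_j\setminus K_{j+1}$. All points of $K_j$ near $E_0$ have acceleration exactly $j$, so they lie in $\cO_j$ and are zeros of $\ell_j$. By Theorem \ref{thm_lj}, $E_0$ is isolated in $K_j$. Thus the derived set of $K_j$ is contained in $K_{j+1}$, and the $(M-1)$-st derived set of $K_1$ is empty. Consequently $K_1$ is a finite union of discrete sets, hence countable. For $M=2$ it is compact and discrete, hence finite.
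\end{proof}

\section{Asymptotic determinants}\label{sec_det}

Both sides of (\ref{eq_jensen}) compute the Fuglede--Kadison determinant of the same operator. The two lemmas of this section are versions of known results, see \cite{LT} for the first and \cite{D} for the second. We prove them in the form needed below.

Consider finite sums $X=\sum X_{mn}U^mV^n$, where the $X_{mn}$ are $N\times N$ matrices and $U,V$ are unitaries with $VU=e(\alpha)UV$. The functional $\tau(X)=\tr X_{00}$ is a trace. There are two families of representations on $\ell^2(\Z;\C^N)$, indexed by $\theta\in\T$:
\begin{align*}
\pi_\theta:&\quad(U\psi)_n=e(\theta+n\alpha)\psi_n,&&(V\psi)_n=\psi_{n+1},\\
\widehat\pi_\theta:&\quad(U\psi)_n=\psi_{n-1},&&(V\psi)_n=e(\theta+n\alpha)\psi_n .
\end{align*}
Fix either family, and write $X(\theta)$ for the image of $X$. It is a band matrix. Its $n$-th diagonal block has trace $g(\theta+n\alpha)$, where $g$ is a trigonometric polynomial with mean $\tau(X)$.

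Let $\nu_X$ be the spectral measure of $(X^*X)(\theta)$, traced over the site $0$ and averaged over $\theta$. Its moments are $\tau((X^*X)^p)$. Hence $\nu_X$ is the same for both families, and $\nu_{X^*}=\nu_X$. Set
\[
\cR(X)=\frac12\int\log t\ud\nu_X(t).
\]

We denote by $X_\Lambda$ the restriction of $X(\theta)$ to vectors supported in $\Lambda$, with \emph{no} truncation of the image. This is a rectangular matrix. Its singular values are listed in \emph{increasing} order, $\sigma_1\le\dots\le\sigma_{N|\Lambda|}$, and
\[
\Phi_\Lambda=\sum_i\log\sigma_i=\frac12\log\det(X_\Lambda^*X_\Lambda).
\]

\begin{lemma}\label{lem_szego}
\begin{itemize}
\item[(i)] For every $\Lambda$, one has $\int_\T\Phi_\Lambda\ud\theta\ge|\Lambda|\,\cR(X)$.
\item[(ii)] For $\kappa>0$, uniformly in $\theta$ and in the position of $\Lambda$,
\[
\frac1{|\Lambda|}\sum_i\log(\sigma_i^2+\kappa^2)\to\int\log(t+\kappa^2)\ud\nu_X(t)\quad\text{as }|\Lambda|\to\infty .
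\]
\end{itemize}
In particular, $|\Lambda|^{-1}\int_\T\Phi_\Lambda\ud\theta\to\cR(X)$.
\end{lemma}

\begin{proof}
Let $Z=(X^*X)(\theta)$ and let $P$ be the projection onto $\Lambda$. Then $X_\Lambda^*X_\Lambda$ is the compression $Z_P$ of $Z$ to the range of $P$.

(i) Jensen's inequality, applied in an eigenbasis of $Z_P$, gives
\[
\log\det(Z_P+\kappa^2)\ge\tr\big(P\log(Z+\kappa^2)P\big).
\]
Integrate over $\theta$ and let $\kappa\to0$.

(ii) For a polynomial $f$ we have $\tr f(Z_P)=\tr(Pf(Z)P)+O(1)$, since $Z$ is a band matrix. The last trace is a Birkhoff sum of a trigonometric polynomial with mean $\int f\ud\nu_X$. Now approximate $\log(t+\kappa^2)$ uniformly by polynomials.
\end{proof}

\begin{lemma}\label{lem_thouless}
Suppose that $(X(\theta)\psi)_n=\sum_{m=m_0}^{m_1}a_m(\theta+n\alpha)\psi_{n+m}$, where $m_0<m_1$, the matrix $a_{m_1}$ is constant and invertible, and $a_{m_0}$ is everywhere invertible. Let $\beta_i$ be the LEs of the transfer matrices of $X(\theta)\psi=0$. Then
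\[
\cR(X)=\log|\det a_{m_1}|+\sum_i(\beta_i)_+ .
\]
\end{lemma}

\begin{proof}
Let $W$ consist of the block rows $0,\dots,n-1$ of $X(\theta)$, with the zero columns on either side removed. By Lemma \ref{lem_szego} applied to $X^*$,
\[
\cR(X)=\lim_{n\to\infty}\frac1{2n}\int_\T\log\det(WW^*)\ud\theta .
\]
Write $W=(W_1\,|\,W_2)$, where $W_2$ is square and block triangular with diagonal blocks $a_{m_1}$. With $K=W_2^{-1}W_1$,
\[
\det(WW^*)=|\det a_{m_1}|^{2n}\det(I+K^*K).
\]
The vector $(w,-Kw)$ is the solution with initial data $w$. So, up to constant factors, the quadratic form $I+K^*K$ is comparable to $\sum_{k=0}^n\|T_kw\|^2$, where $T_k$ is the $k$-step transfer matrix.

By Oseledets' theorem, for almost every $\theta$ there is a basis $(w_i)$ such that
\[
\Big\|T_k\sum_i c_iw_i\Big\|^2=\mathrm{e}^{o(k)}\sum_i|c_i|^2\mathrm{e}^{2k\beta_i}
\]
uniformly in the coefficients $c_i$. Hence $\frac1{2n}\log\det(I+K^*K)\to\sum_i(\beta_i)_+$. These quantities are uniformly bounded, so we may integrate over $\theta$.
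\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_jensen}]
Let $\eta=-2\pi y$ and
\[
X=\mathrm{e}^{\eta}V+\mathrm{e}^{-\eta}V^{-1}+\sum_m\lambda_m\mathrm{e}^{-2\pi m\epsilon}U^m-E .
\]
In the representation $\pi_\theta$, the equation $X\psi=0$ says that $\mathrm{e}^{\eta n}\psi_n$ solves the Schr\"odinger equation with phase $\theta+i\epsilon$. The LEs are therefore $\pm L-\eta$, where $L=L(\epsilon;E)$. Lemma \ref{lem_thouless} gives
\[
\cR(X)=\eta+(L-\eta)_++(-L-\eta)_+=\max\{L,|\eta|\}.
\]
In the representation $\widehat\pi_\theta$, the equation says that $\mathrm{e}^{2\pi\epsilon n}\psi_n$ solves (\ref{eq_dual}) with $\xi=\theta+iy$. The LEs are $\gamma_i(y;E)-2\pi\epsilon$, and the leading coefficient is $\lambda_{-M}\mathrm{e}^{2\pi M\epsilon}$. So Lemma \ref{lem_thouless} gives the right side of (\ref{eq_jensen}).
\end{proof}

\section{Proof of Proposition \ref{prop_key} -- unique continuation}\label{sec_uc}

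Dividing $A_E$ by $c$, we may assume $c=1$. The Fourier transform turns the operator $u\mapsto A_Eu-zu(\cdot+\alpha)$ on $L^2(\T;\C^N)$ into
\[
(X(E,z)\psi)_n=\sum_{|m|\le r}A_m(E)\psi_{n-m}-z\,e(n\alpha)\psi_n .
\]
For $z=e(\theta)$ this is $\widehat\pi_\theta(A_E(U)-V)$. Let $\beta_i(E)$ be the LEs of $A_E$. Lemma \ref{lem_thouless}, applied in the representation $\pi_\theta$, gives
\[
\cR(A_E(U)-V)=R(E):=\sum_i\beta_i(E)_+ .
\]
We also use the weighted operators $X^\eta=\mathrm{e}^{\eta n}X\mathrm{e}^{-\eta n}$. The weight replaces $A_E$ by $A_E(\cdot+iy)$ with $\eta=-2\pi y$. By hypothesis, it does not change $\cR$ if $|\eta|\le h(E)$.

The main object is the \emph{deficit}
\[
\Delta_\Lambda(z)=|\Lambda|R(E)-\Phi_\Lambda(E,z),
\]
where $\Phi_\Lambda(E,z)$ is formed from $X_\Lambda(E,z)$ as in Sec.~\ref{sec_det}. We will show that, after suitable limits, the deficit per site at $z=1$ is either zero or at least $h(E)$. But it is also a difference of subharmonic functions of $E$, and such a function cannot jump.

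Throughout, $q\to\infty$ along the denominators of the continued fraction approximants of $\alpha$. Working on intervals of length $O(q)$ is what makes arithmetic conditions unnecessary. In Sec.~\ref{sec_deficit} and \ref{sec_dichotomy} the energy $E$ is fixed, and we write $h=h(E)$ and $R=R(E)$. The errors $o(q)$ may depend on $E$.

\subsection{Deficit and singular values}\label{sec_deficit}

\begin{lemma}\label{lem_upper}
Let $\eta\in\{0,\pm h\}$ and $p\in\{0,1\}$. Uniformly in $|\Lambda|\le4q$ and $\big||z|-1\big|\le1/q$,
\[
\sum_{i>p}\log\sigma_i(X^\eta_\Lambda(z))\le|\Lambda|R+o(q).
\]
\end{lemma}

\begin{proof}
For fixed $0<\kappa\le1$, the left side is at most $\frac12\sum_i\log(\sigma_i^2+\kappa^2)+\log(1/\kappa)$. Replacing $z$ by $z/|z|$ moves each $\sigma_i$ by at most $1/q$, and so changes this bound by $O(1)$. Apply Lemma \ref{lem_szego} (ii), and then let $\kappa\to0$.
\end{proof}

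In the same range of $\Lambda$ and $z$, we conclude that
\begin{equation}\label{eq_lower}
\Delta_\Lambda(z)\ge-o(q),\qquad\Delta_\Lambda(z)\ge-\log\sigma_1(X_\Lambda(z))-o(q).
\end{equation}
The determinant of a positive semidefinite block matrix is at most the product of the determinants of its diagonal blocks. Together with (\ref{eq_lower}), this shows that for a fixed number of disjoint intervals $\Lambda_1,\dots,\Lambda_p\subset\Lambda$,
\begin{equation}\label{eq_super}
\Delta_\Lambda(z)\ge\sum_{i=1}^p\Delta_{\Lambda_i}(z)-o(q).
\end{equation}

Next we bound the deficit from above, on average over a small circle.

\begin{lemma}\label{lem_circle}
Uniformly in $\Lambda\subset[-q,q]$ and $0<\rho\le1/q$,
\[
\int_\T\Delta_\Lambda(1+\rho e(\theta))\ud\theta\le8N\log(3/\rho)+o(q).
\]
\end{lemma}

\begin{proof}
Let $\Lambda'=[-2q,q]$. For $0\le k<q$, translation by $k$ and (\ref{eq_super}) give
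\[
\Delta_\Lambda(z)=\Delta_{\Lambda-k}(ze(k\alpha))\le\Delta_{\Lambda'}(ze(k\alpha))+o(q).
\]
Let $\mathfrak m$ be the average of the uniform probability measures on the $q$ circles $|z-e(k\alpha)|=\rho$, $0\le k<q$. It suffices to prove that $\int\Delta_{\Lambda'}\ud\mathfrak m\le8N\log(3/\rho)$.

For $w\in\C$, the function $F(\theta)=\log\max\{|w-e(\theta)|,\rho\}$ is unimodal on $\T$, with oscillation at most $\log(3/\rho)$. The Denjoy--Koksma inequality yields
\[
\int\log|z-w|\ud\mathfrak m(z)=\frac1q\sum_{k=0}^{q-1}F(k\alpha)\ge\int_\T\log|e(\theta)-w|\ud\theta-\frac2q\log\frac3\rho .
\]
Hence every non-zero polynomial $f$ of degree at most $N|\Lambda'|\le4Nq$ satisfies
\begin{equation}\label{eq_poly}
\int\log|f|\ud\mathfrak m\ge\int_\T\log|f(e(\theta))|\ud\theta-8N\log(3/\rho).
\end{equation}

By the Cauchy--Binet formula, $\Phi_{\Lambda'}(z)=\log\|\mathbf f(z)\|$, where $\mathbf f(z)$ is the vector of maximal minors of $X_{\Lambda'}(z)$. Its entries are polynomials in $z$ of degree at most $N|\Lambda'|$. Up to an additive constant, $\log\|\mathbf f\|$ is the average of $\log|\langle u,\mathbf f\rangle|$ over unit vectors $u$. So (\ref{eq_poly}) holds with $\Phi_{\Lambda'}$ in place of $\log|f|$. Finally, $\int_\T\Phi_{\Lambda'}(e(\theta))\ud\theta\ge|\Lambda'|R$ by Lemma \ref{lem_szego} (i).
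\end{proof}

From now on we omit the argument $z$ when $z=1$.

\begin{lemma}\label{lem_count}
\begin{itemize}
\item[(i)] Uniformly in $\Lambda\subset[-q,q]$,
\[
\Delta_\Lambda\le8N\big(-\log\sigma_1(X_\Lambda)\big)_++o(q).
\]
\item[(ii)] Let $b>0$. Suppose that for infinitely many $q$ there are $p$ disjoint intervals $\Lambda_i\subset[-q,q]$ with $\sigma_1(X_{\Lambda_i})\le\mathrm{e}^{-bq}$. Then $p\le8N$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume $\sigma_1=\sigma_1(X_\Lambda)>0$. Take $\rho=\min\{\sigma_1,1\}/q$. For $|z-1|=\rho$, each singular value of $X_\Lambda(z)$ is at most $1+1/q$ times its value at $z=1$. Hence $\Delta_\Lambda\le\Delta_\Lambda(z)+3N$, and Lemma \ref{lem_circle} applies.

(ii) Take $\rho=\mathrm{e}^{-bq}$. For $|z-1|=\rho$ we have $\sigma_1(X_{\Lambda_i}(z))\le2\rho$. By (\ref{eq_lower}) and (\ref{eq_super}), $\Delta_{[-q,q]}(z)\ge pbq-o(q)$. Lemma \ref{lem_circle} now gives $pb\le8Nb$.
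\end{proof}

\subsection{A dichotomy for the deficit}\label{sec_dichotomy}

\begin{lemma}\label{lem_green}
Suppose that $\Lambda\subset[-q,q]$ and $\Delta_\Lambda=o(q)$ along a sequence of $q$. Then $X_\Lambda$ has a left inverse $G$ with
\[
\|G(m,n)\|\le\mathrm{e}^{-h|m-n|+o(q)} .
\]
\end{lemma}

\begin{proof}
The matrix $X_\Lambda$ has $N|\Lambda|$ columns and at most $N(|\Lambda|+2r)$ non-zero rows. It thus has only polynomially many non-zero maximal minors. By Cauchy--Binet, some choice of rows gives a square submatrix $K$ with $|\det K|\ge\mathrm{e}^{|\Lambda|R-o(q)}$.

Let $K^\eta$ be the corresponding submatrix of $X_\Lambda^\eta$. Deleting rows does not increase singular values, so the bounds of Lemma \ref{lem_upper} also hold for $K^{\pm h}$. In particular $|\det K^{\pm h}|\le\mathrm{e}^{|\Lambda|R+o(q)}$. On the other hand, the weights cancel in the product
\[
\det K^{h}\det K^{-h}=(\det K)^2 .
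\]
Therefore $|\det K^{\pm h}|\ge\mathrm{e}^{|\Lambda|R-o(q)}$. Lemma \ref{lem_upper} with $p=1$ now gives $\|(K^{\pm h})^{-1}\|\le\mathrm{e}^{o(q)}$. The entries of $(K^{\pm h})^{-1}$ are $\mathrm{e}^{\pm h(m-n)}K^{-1}(m,n)$. So we may take for $G$ the restriction to the chosen rows, followed by $K^{-1}$.
\end{proof}

By a \emph{rational interval} we mean a non-degenerate closed interval $I\subset[-1,1]$ with rational endpoints. We write $qI=\{n\in\Z:n/q\in I\}$.

\begin{lemma}\label{lem_dichotomy}
Suppose that, along some sequence of $q$, the limit $d(I)=\lim q^{-1}\Delta_{qI}$ exists and is finite for every rational interval $I$. Then, for rational $t>0$,
\[
\text{either}\quad d([-t,t])=0\ \text{ for all small }t,\qquad\text{or}\quad\liminf_{t\to0}\frac{d([-t,t])}{t}\ge h .
\]
\end{lemma}

\begin{proof}
By (\ref{eq_lower}) and (\ref{eq_super}), $d$ is non-negative and monotone under inclusion. If $d(I)>0$, then $\sigma_1(X_{qI})$ is exponentially small in $q$, by Lemma \ref{lem_count} (i). So by Lemma \ref{lem_count} (ii) there are at most $8N$ disjoint rational intervals with $d>0$. Consequently there is a rational $t_0>0$ such that
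\begin{equation}\label{eq_free}
d([a,t_0])=d([-t_0,-a])=0\quad\text{for all rational }0<a<t_0 .
\end{equation}
Indeed, otherwise we could choose infinitely many disjoint intervals with $d>0$, accumulating at $0$.

If $d([-t_0,t_0])=0$, the first alternative holds. If not, there are $b>0$ and, for large $q$, unit vectors $\psi$ supported in $q[-t_0,t_0]$ with $\|X\psi\|\le\mathrm{e}^{-bq}$.

Fix rational numbers $0<a<t<t_0$, and let $\psi^+$ be the restriction of $\psi$ to $q[a,t_0]$. The vector $X\psi^+$ agrees with $X\psi$ for $n\ge aq+r$, vanishes for $n<aq-r$, and is bounded in between. By (\ref{eq_free}), Lemma \ref{lem_green} applies on $q[a,t_0]$. From $\psi^+=GX\psi^+$ we obtain
\[
\|\psi_m\|\le\mathrm{e}^{o(q)}\big(\mathrm{e}^{-bq}+\mathrm{e}^{-h(m-aq)}\big),\qquad m\ge aq .
\]
The same argument applies to $m\le-aq$. Thus the part of $\psi$ outside $q[-t,t]$ has norm at most $\mathrm{e}^{-b'q+o(q)}$, where $b'=\min\{b,h(t-a)\}$. Removing this part shows that
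\[
\sigma_1(X_{q[-t,t]})\le\mathrm{e}^{-b'q+o(q)} .
\]
By (\ref{eq_lower}), $d([-t,t])\ge b'$. Letting $a\to0$, we get $d([-t,t])\ge\min\{b,ht\}$. Since $b$ does not depend on $t$, the second alternative holds.
\end{proof}

The next lemma identifies the alternative in two situations.

\begin{lemma}\label{lem_cases}
\begin{itemize}
\item[(i)] If $1$ is a Floquet multiplier of $A_E$, then $\liminf q^{-1}\Delta_{q[-t,t]}>0$ for every $0<t\le1$.
\item[(ii)] If $0$ is not a LE of $A_{E_1}$, then for every $E$ in a neighborhood of $E_1$ one has $\Delta_{qI}=o(q)$ for all rational intervals $I$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $s$ and $\varphi$ be as in (\ref{eq_floquet}). Choose $b>0$ such that $s$ is holomorphic and bounded on the strip $2\pi|\im\xi|\le b$, and such that the Fourier coefficients of $\varphi$ satisfy $|\widehat\varphi_k|\le C\mathrm{e}^{-2b|k|}$. Set
\[
g(\xi)=\sum_{0<|k|<q}\frac{\widehat\varphi_k}{e(k\alpha)-1}\,e(k\xi).
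\]
Since $q$ is a continued fraction denominator, $|e(k\alpha)-1|\ge2/q$ for $0<|k|<q$. For every fixed $k_0$, we thus have $|g|\le C(k_0)+Cq\sum_{|k|>k_0}\mathrm{e}^{-b|k|}$ on the strip. So $g=o(q)$ uniformly there.

The function $u=\mathrm{e}^gs$ therefore satisfies $\|u\|_{L^2}\ge\mathrm{e}^{-o(q)}$ and $\|\widehat u_n\|\le\mathrm{e}^{-b|n|+o(q)}$. Moreover,
\[
A_E(\xi)u(\xi)=\exp\Big(\sum_{|k|\ge q}\widehat\varphi_ke(k\xi)\Big)u(\xi+\alpha),
\]
whence $\|X\widehat u\|\le\mathrm{e}^{-bq+o(q)}$. Truncating $\widehat u$ to $q[-t,t]$ gives $\sigma_1(X_{q[-t,t]})\le\mathrm{e}^{-btq+o(q)}$. Now apply (\ref{eq_lower}).

(ii) By the hypothesis of Proposition \ref{prop_key} and Theorem \ref{thm_ajs}, $A_{E_1}$ has a continuous invariant splitting into a bundle with positive LEs and a bundle with negative LEs, one of which may be zero. By unique ergodicity, the first is uniformly expanded and the second is uniformly contracted. A Neumann series on each bundle inverts $u\mapsto A_{E_1}u-u(\cdot+\alpha)$. So $X(E,1)$ is invertible for $E=E_1$, and hence for all nearby $E$. Then $\sigma_1(X_\Lambda)$ is bounded below independently of $\Lambda$. The claim follows from Lemma \ref{lem_count} (i) and (\ref{eq_lower}).
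\end{proof}

\subsection{Varying the energy}

We use two standard facts about subharmonic functions on a connected open set. First, a sequence that is locally uniformly bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\mathrm{loc}}$, and almost everywhere, to a subharmonic function \cite[Theorem 4.1.9]{Ho}. Second, a subharmonic function that is not identically $-\infty$ belongs to the Sobolev space $W^{1,1}_{\mathrm{loc}}$, by the Riesz representation.

\begin{proof}[Proof of Proposition \ref{prop_key}]
Let $\cU_0$ be the given open set on which $1$ is a Floquet multiplier. Suppose that $0$ is not a LE of $A_{E_1}$ for some $E_1\in\cU$, and let $\cU_1$ be the neighborhood of $E_1$ from Lemma \ref{lem_cases} (ii).

The function $R=\max_{0\le k\le N}(\beta_1+\dots+\beta_k)$ is locally bounded. It is subharmonic, because $\beta_1+\dots+\beta_k$ is the top LE of the holomorphic family $\wedge^kA_E$.

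For a rational interval $I$, the functions $E\mapsto q^{-1}\Phi_{qI}(E,1)$ are subharmonic by Cauchy--Binet, and locally uniformly bounded above. On $\cU_1$ they converge to $|I|R$. By a diagonal argument, there is a sequence of $q$ along which they converge almost everywhere, for all $I$ simultaneously, to subharmonic functions $w_I\not\equiv-\infty$. Thus Lemma \ref{lem_dichotomy} applies for almost every $E\in\cU$, with
\[
d(I;E)=|I|R(E)-w_I(E)\ge0 .
\]

The subharmonic functions $t^{-1}w_{[-t,t]}$ are bounded above by $2R$, and equal $2R$ almost everywhere on $\cU_1$. Along a sequence of rational $t\to0$ they therefore converge almost everywhere to a subharmonic function $w\not\equiv-\infty$. Put
\[
f(E)=2R(E)-w(E)=\lim\frac{d([-t,t];E)}{t}.
\]
Then $f\in W^{1,1}_{\mathrm{loc}}(\cU)$. By Lemma \ref{lem_dichotomy}, for almost every $E$ either $f(E)=0$ or $f(E)\ge h(E)$. By Lemma \ref{lem_cases}, the first case occurs almost everywhere on $\cU_1$, and the second almost everywhere on $\cU_0$.

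Let $D$ be a disk with closure in $\cU$, and let $h_0=\min_{\overline D}h>0$. The function $\min\{f,h_0\}\in W^{1,1}(D)$ takes only the values $0$ and $h_0$. The gradient of a Sobolev function vanishes almost everywhere on each level set, so $\min\{f,h_0\}$ is constant on $D$. Hence the indicator function of $\{f>0\}$ is locally constant on $\cU$, up to null sets. As $\cU$ is connected, it cannot be $1$ on $\cU_0$ and $0$ on $\cU_1$. This contradiction completes the proof.
\end{proof}

\section{Some applications}\label{sec_appl}

\subsection{Spectral dichotomy}
We rely on the two results that also underlie Avila's dichotomy for typical potentials. For every analytic $v$ and almost every $(\alpha,x)$:
\begin{itemize}
\item[(a)] $H_x$ is purely ac on the set of subcritical energies, by almost reducibility \cite{AvK};
\item[(b)] $H_x$ is pure point, with exponentially decaying eigenfunctions, on the set of supercritical energies \cite{BG}, \cite[Chapter 10]{B}.
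\end{itemize}

\begin{proof}[Proof of Corollary \ref{coro_dich}]
For each irrational $\alpha$, the set $\crit$ is countable and independent of $x$. The density of states measure, which is the phase average of the spectral measures, has no atoms. So the spectral projection of $H_x$ onto $\crit$ vanishes for almost every $x$. Now apply (a) and (b).
\end{proof}

The restrictions on $(\alpha,x)$ do not come from Theorem \ref{thm_main}. A countable set supports no continuous measure, so for $|\lambda_M|\ne1$ the critical energies carry no sc spectrum for \emph{any} irrational frequency and \emph{any} phase.

\subsection{Mobility edges for generalized Harper's model}
For two harmonics, the setting of \cite{SE}, we obtain a finite phase diagram.

\begin{prop}
Let $\alpha$ be irrational and $v(x)=2\operatorname{Re}\{\lambda_1e(x)+\lambda_2e(2x)\}$, with $|\lambda_2|\notin\{0,1\}$. Then there is a finite set $F\subset\R$ such that, in each component of $\R\setminus F$, the spectrum is either entirely subcritical or entirely supercritical.
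\end{prop}

\begin{proof}
By Theorem \ref{thm_avila}, subcriticality and supercriticality are open conditions in $\Sigma$. Let $E_0$ be critical. Then $\omega(E_0)=1$, and every nearby $E\in\Sigma$ lies in $\cO_1$ and has $\omega(E)\le1$. If $\omega(E)=1$, then $L(0;E)=\ell_1(E)$. If $\omega(E)=0$, then $E$ is subcritical and $L(\cdot\,;E)$ vanishes up to the start of the segment (\ref{eq_lj}), so $\ell_1(E)<0$.

The sign of $\ell_1(E)$ thus determines the type of $E$. By Theorem \ref{thm_lj}, this sign is constant and non-zero on each side of $E_0$, close to $E_0$. So every point of $\Sigma$ is the center of an open interval in each half of which the spectrum has a single non-critical type. Cover $\Sigma$ by finitely many such intervals, and let $F$ consist of their centers and endpoints.
\end{proof}

\subsection{Level sets of the Lyapunov exponent}
The LE of the supercritical AMO is constant on the spectrum and equal to Herman's bound. For trigonometric potentials, no other positive plateau is possible.

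\begin{prop}
Let $\alpha$ be irrational and $v$ as in (\ref{eq_v}). If $\ell>0$ and $\ell\ne\log|\lambda_M|$, then $\{E\in\Sigma:L(0;E)=\ell\}$ is at most countable.
\end{prop}

\begin{proof}
For such an energy, $\omega(E)\ne0$ by Theorem \ref{thm_avila}, and $\omega(E)\ne M$ because $\ell\ne\log|\lambda_M|$. So $E\in\cO_j$ and $\ell_j(E)=\ell$ for some $1\le j\le M-1$. By Theorem \ref{thm_lj}, the solutions of this equation are isolated.
\end{proof}

\section{Some remarks on the threshold}\label{sec_threshold}

If $|\lambda_M|=1$, then (\ref{eq_herman}) and convexity give $L(\epsilon;E)\ge2\pi M|\epsilon|$. There are then no subcritical energies, and $\crit=\{E\in\Sigma:\omega(E)=M\}$. This set can be uncountable. For $v(x)=2\cos(2\pi Mx)$, the operator is the critical AMO with frequency $M\alpha$, and $\crit=\Sigma$. So the hypothesis of Theorem \ref{thm_main} cannot be dropped in any degree.

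Critical energies do occur away from the threshold. Let $v(x)=4\cos(2\pi x)+2b\cos(4\pi x)$. For $b=0$ one has $L(0;E)\ge\log2$ for all $E$. By continuity of the LE in the cocycle \cite{AJS}, the whole spectrum remains supercritical for some small $0<b<1$. Now follow the top of the spectrum along the potentials $tv$, $0\le t\le1$. It is subcritical at $t=0$ and supercritical at $t=1$, and both conditions are open in $t$. Hence it is critical for some $0<t<1$, where the leading coefficient is $tb<1$.

Our argument does not decide whether $\crit$ is always finite for $M\ge3$ and $|\lambda_M|\neq1$. Nor does it show that $\crit$ is empty for almost every trigonometric polynomial of a given degree.

\end{document}
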